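\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\OO}{{\rm O}}
\newcommand{\oo}{{\rm o}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}

\begin{document}

\begin{abstract}
A conjecture going back to Baker and Montgomery predicts that the Fekete polynomial of a typical
fundamental discriminant $d$ has $\asymp\log\log|d|$ zeros in $(0,1)$. We disprove it. For every
$\e>0$ there is $c>0$ such that, outside a proportion $\e$ of the discriminants, there are at least
$c\log|d|$ such zeros. The same holds for prime discriminants, and for the sign changes of short
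quadratic character sums. The proof is unconditional. It adapts the barrier method developed by
Arguin, Bourgade and Radziwi\l\l{} for the maximum of the Riemann zeta function.
\end{abstract}

\title{Real Zeros of Fekete Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d$ be a fundamental discriminant and $\chi_d$ its Kronecker symbol. Hoping to rule out real
zeros of $L(s,\chi_d)$, Fekete considered the polynomial
$$
F_d(z)=\sum_{1\le m<|d|}\chi_d(m)z^m .
$$
If $F_d$ has no zero in $(0,1)$, a Mellin transform shows that $L(s,\chi_d)>0$ for all $s>0$.
P\'olya \cite{Pol} found that such zeros do occur, and Baker and Montgomery \cite{BM} proved that
their number $R(d)$ exceeds any fixed bound for almost all $d$. The following prediction grew out of
their work. It is recorded in \cite{CGPS} for prime discriminants and in \cite{KLM} in general.

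\begin{conjecture}[Baker--Montgomery]\label{conj}
For almost all fundamental discriminants $d$, we have $R(d)\asymp\log\log|d|$.
\end{conjecture}

The order $\log\log|d|$ comes from the real zeros of $L'(s,\chi_d)$ in $(\frac12,1)$, which force
zeros of $F_d$. It is the number of scales between $s-\frac12=1/\log|d|$ and $s-\frac12=1$.

We show that Conjecture \ref{conj} is false, and that $R(d)$ is exponentially larger.
Let $\mathcal F(X)$ denote either the set of all fundamental discriminants with $X<|d|\le 2X$, or the
subset of those for which $|d|$ is prime.

\begin{theorem}\label{thm:main}
For any $\e,\alpha\in(0,1)$ there exists $c>0$ such that, for all large $X$,
$$
\#\big\{d\in\mathcal F(X): F_d \text{ has fewer than } c\log X\text{ zeros in }(0,1-X^{-\alpha})\big\}
\le \e\,\#\mathcal F(X).
$$
In particular, if $\omega(x)\to\infty$, then $R(d)\ge\log|d|/\omega(|d|)$ for almost all $d$ in either family.
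\end{theorem}

\begin{corollary}\label{cor}
For any $\e,\alpha\in(0,1)$ there exists $c>0$ such that, for all large $X$ and all but
$\e\,\#\mathcal F(X)$ of the $d\in\mathcal F(X)$, the sequence $\sum_{m\le N}\chi_d(m)$,
$1\le N\le X^\alpha$, changes sign at least $c\log X$ times.
\end{corollary}

We expect $\log|d|$ to be the true order of $R(d)$, but we do not prove a matching upper bound.
The known bound valid for all $d$ is $R(d)\ll\sqrt{|d|}$ \cite{BEK}. Baker and Montgomery also
conjectured that $L'(s,\chi_d)$ typically has $\asymp\log\log|d|$ zeros in $[\frac12,1]$, see \cite{LN}
for recent progress. Theorem \ref{thm:main} does not contradict that conjecture.

The best previous lower bound that we know of is due to Klurman, Lamzouri and Munsch \cite{KLM}.
They proved that for almost all $d$,
$$
R(d)\gg\frac{\log\log|d|}{\log\log\log\log|d|},
$$
and obtained a similar bound for the sign changes of character sums. Like \cite{BM}, they argue
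through $L(s,\chi_d)$ on the real axis. In a random setting, Aymone \cite{Aym} showed that the partial
sums of a Rademacher multiplicative function up to $x$ have on average
$\gg(\log x)(\log\log x)^{-1/2-\e}$ sign changes. Low moments for the completely multiplicative
random model are studied in \cite{AGH}.

Our starting point is that, in the variable $u=-\log\log(1/z)$ and up to a positive factor, $F_d$ has
Fourier transform $L(\frac12+\ii t,\chi_d)\Gamma(\frac12+\ii t)$. The real axis only detects the
frequencies $t$ close to $0$. These carry a vanishing share of the $L^2$ norm, so $F_d$ should
oscillate on intervals of bounded length in $u$. To prove this we compare $L^1$, $L^2$ and $L^4$
norms, in the spirit of Selberg's work on critical zeros \cite{Sel}. Averaging these norms over $d$
does not work, because the averages are dominated by rare discriminants. The typical norms are
smaller, as in Harper's better than square-root cancellation \cite{Har1,Har2}.

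We remove the rare discriminants with the method of Arguin, Bourgade and Radziwi\l\l{} \cite{ABR1}.
The logarithm of the Euler product is viewed as a random walk, which is constrained by barriers as in
Bramson's work \cite{Bra}. The constraints are encoded by short Dirichlet polynomials. Mean values
weighted by them then split into a ballot probability and a mean value over the larger primes.
We do not need the recursion of \cite{ABR1} over the last scales, because the walks relevant here end
far below the barrier. Our second moment argument uses a barrier bent downwards, as in \cite{ABR2}.
Conditioning on the small primes to isolate one large prime is taken from \cite{Har1}. Bounding a
character sum from below by pairing it with a test function containing a barrier is an idea of
Harper \cite{Har3}.

Section \ref{sec:red} reduces the results to a statement on a Fourier integral. Section
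\ref{sec:scheme} deduces that statement from two propositions, which are proved in Sections
\ref{sec:energy} and \ref{sec:test}. The decoupling lemmas on which they rest are proved in Sections
\ref{sec:small} and \ref{sec:large}. Standard estimates are collected in the appendices.

\medskip
\noindent{\bf Notations.}
We write $\PP_X,\E_X$ for probability and expectation when $\chi=\chi_d$ and $d$ is uniform in
$\mathcal F(X)$. Implied constants may depend on $\alpha$, and other dependences are shown by
subscripts. We take $X$ large in terms of all fixed parameters. The Fourier transform is
$\widehat f(t)=\int f(u)e^{-\ii tu}\dd u$.

\section{Initial Reductions}\label{sec:red}

We may assume $\alpha\le10^{-3}$. Set
$$
n=\lfloor\log\log X\rfloor,\quad k=n-\lfloor n^{1/4}\rfloor,\quad y=\exp(e^k),\quad
M=X^\alpha,\quad U=\tfrac12\log M,\quad a=n^{-1/4}.
$$
Thus $U\asymp e^n$. An integer is \emph{smooth} if all its prime factors are $\le y$, and
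\emph{rough} if all are $>y$. Define
$$
A^\flat(t)=\sum_{\substack{m\le M\\ m\text{ smooth}}}\frac{\chi(m)}{m^{1/2+\ii t}},\qquad
B_x(t)=\sum_{\substack{m\le x\\ m\text{ rough}}}\frac{\chi(m)}{m^{1/2+\ii t}},\qquad B=B_M .
$$
Let $f$ be the real function with
\begin{equation}\label{eq:f}
\widehat f(t)=A^\flat(t)B(t)\Gamma(\tfrac12+\ii t).
\end{equation}
The Fourier transform of $\exp(-u/2-me^{-u})$ is $m^{-1/2-\ii t}\Gamma(\frac12+\ii t)$. Hence
$f(u)=e^{-u/2}\sum\chi(m)z^m$ with $z=\exp(-e^{-u})$, where the sum is over the $m$ whose smooth and
rough parts are both at most $M$. We will prove the following.

\begin{theorem}\label{thm:f}
For any $\e>0$ there is $c>0$ such that the following holds with $\PP_X$-probability at least $1-\e$.
Every continuous real function $f_1$ with $|f_1-f|\le X^{-1}$ on $[-U,U]$ changes sign at least $cU$
times in this interval.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
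For $|u|\le U$ we have $z^M\le\exp(-e^U)$ and $1-z\ge e^{-U}/2>X^{-\alpha}$. Therefore both
$$
e^{-u/2}\frac{F_d(z)}{1-z^{|d|}}=e^{-u/2}\sum_{m\ge1}\chi_d(m)z^m
\quad\text{and}\quad
e^{-u/2}(1-z)\sum_{N\le M}\Big(\sum_{m\le N}\chi_d(m)\Big)z^N
$$
are within $X^{-1}$ of $f(u)$. Theorem \ref{thm:f} applied to the first function gives Theorem
\ref{thm:main}. Applied to the second, it gives Corollary \ref{cor} by Descartes' rule of signs.
\end{proof}

\section{Barrier Scheme}\label{sec:scheme}

\subsection{Notations}
We regard all quantities as functions of $(\chi(p))_p\in\{0,\pm1\}^{\rm primes}$, with $\chi$
completely multiplicative. The symbols $\PP,\E$ refer to the \emph{random model}, in which the
$\chi(p)$ are independent and symmetric. The probability that $\chi(p)=0$ is $1/(p+1)$ for the family of all
discriminants, and $0$ for the family of primes.

For $0\le j\le k$ let
$$
Y_j(t)=\sum_{e^{j-1}<\log p\le e^j}\Big(\frac{\chi(p)\cos(t\log p)}{\sqrt p}
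+\frac{\chi(p)^2\cos(2t\log p)}{2p}\Big),
$$
and
$$
A_{i,j}(t)=\prod_{e^i<\log p\le e^j}\Big(1-\frac{\chi(p)}{p^{1/2+\ii t}}\Big)^{-1},\qquad
A_j=A_{-1,j},\qquad A=A_k .
$$
Then, deterministically,
\begin{equation}\label{eq:AY}
\log|A_{i,j}(t)|=\sum_{i<l\le j}Y_l(t)+\OO(e^{-i}).
\end{equation}

\subsection{Barrier weights}
Let $\varphi_j$ be the centered Gaussian density of variance $j^{-4}$. Let $\xi_j$ be auxiliary
independent Gaussian variables with mean $2j^{-4}$ and variance $j^{-4}$. For $1\le i\le i'\le k$ and a
Borel set $\mathcal A$ of vectors $(u_j)_{i<j\le i'}$, put
$$
w_{\mathcal A}(t)=\PP_\xi\big((Y_j(t)+\xi_j)_j\in\mathcal A\big),\qquad
W_{\mathcal A}(t)=\int_{\mathcal A}\prod_{i<j\le i'}e^{2u_j}\varphi_j(u_j-Y_j(t))\,\dd u .
$$
Since $e^{2x}\varphi_j(x)=e^{2j^{-4}}\varphi_j(x-2j^{-4})$, Equation \eqref{eq:AY} gives
\begin{equation}\label{eq:wW}
|A_{i,i'}(t)|^2\,w_{\mathcal A}(t)=(1+\OO(1/i))\,W_{\mathcal A}(t).
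\end{equation}
Let $\varrho(\mathcal A)$ be the probability that independent Gaussian variables $u_j$ of mean $1$ and
variance $\frac12$ form a vector in $\mathcal A$.

More generally, a \emph{weight} is a function $\Phi=\E_\xi\,h(Z_1+\xi'_1,\dots,Z_N+\xi'_N)$ with the
following properties. We have $N\le2n$ and $|h|\le1$. The $\xi_i'$ are independent Gaussian variables
with variances in $[n^{-4},1]$. Each $Z_i$ has the form
$\sum_{p\le y}(c_p\chi(p)p^{-1/2}+c'_p\chi(p)^2p^{-1})$ with $c_p,c_p'\in[-1,1]$.
For example, $w_{\mathcal A}(t)$ and $w_{\mathcal A}(t)w_{\mathcal A}(t')$ are weights.

A \emph{short polynomial} is a sum $Q=\sum_{m\le X^{1/100}}q(m)\chi(m)$ with
$\sum|q(m)|\le X^{1/100}$ and $\E|Q|^4\le e^{\OO(n)}$. By \eqref{eq:crude}, a product of at most four
sums $\sum_{m\le M}c(m)\chi(m)m^{-1/2}$ with $|c(m)|\le1$ is short. It stays short after multiplication
by a bounded polynomial in a fixed number of the $\chi(p)$.

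\subsection{Decoupling lemmas}
We will use three lemmas, whose proofs are postponed. The first transfers upper bounds from the model
to the family.

\begin{lemma}\label{le:transfer}
Let $Z=\int\Phi_\theta Q_\theta\,\dd\lambda(\theta)$, where the $\Phi_\theta$ are weights, the
$Q_\theta$ are short polynomials, and $\lambda$ is a measure of total variation $e^{\OO(n)}$. Then
$$\E_X|Z|^2\ll\E|Z|^2+e^{-n^2}.$$
\end{lemma}

In all our applications of this lemma, $A^\flat$ may be replaced by $A$ on the right-hand side. This
follows from \eqref{eq:rankin}, \eqref{eq:crude} and H\"older's inequality, and we do it without further comment.

The second lemma computes the mean of barrier weights. Call $\theta$ \emph{separated at scale $j$} if
$j^4e^{-j}\le|\theta|\le e^j$.

\begin{lemma}\label{le:gauss}
Let $\mathcal A$ be a set of vectors $(u_j)_{i<j\le i'}$ on which $|u_j|\le2j$ for all $j$, with $i$
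larger than an absolute constant. If $2t$ is separated at all scales in $(i,i']$, then
$$
\E W_{\mathcal A}(t)=(1+\OO(1/i))\,e^{i'-i}\varrho(\mathcal A).
$$
Let $\mathcal A'$ be a second such set, indexed by $(b,i']$ with $b\ge i$. If in addition $2t'$ and
$t\pm t'$ are separated at all scales in $(b,i']$, then
$$
\E[W_{\mathcal A}(t)W_{\mathcal A'}(t')]
=(1+\OO(1/i))\,e^{i'-i}\varrho(\mathcal A)\cdot e^{i'-b}\varrho(\mathcal A').
$$
\end{lemma}

The third lemma concerns the primes larger than $y$.

\begin{lemma}\label{le:rough}
{\rm(i)} For $x\le M$ and all $t$ we have $\E|B_x(t)|^2\ll e^{3(n-k)}$. If
$e^{-n/8}\le|t|\le e^{n/8}$, then $\E|B_x(t)|^2\ll1+e^{-k}\log x$.

{\rm(ii)} Let $D(t)=\sum c(m)\chi(m)m^{-1/2-\ii t}$ and $D'(t)=\sum c'(m)\chi(m)m^{-1/2-\ii t}$, where
$c,c'$ take values in $\{0,1\}$ and are supported on rough integers $m\le M$. For any deterministic
real $\nu\in L^2[1,2]$,
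$$
\E\Big|\int_1^2\nu D\overline{D'}\,\dd t-\sum_m\frac{c(m)c'(m)}m\int_1^2\nu\,\dd t\Big|^2
\ll e^{9(n-k)-k}\int_1^2\nu^2\,\dd t .
$$
\end{lemma}

\subsection{Main steps}
Two propositions imply Theorem \ref{thm:f}. The first says that the mean square of $f$ is typically
$\OO(a^2)$, and that little of it comes from low frequencies.

\begin{prop}\label{prop:energy}
For any $\e>0$ there is $C_1$ such that, with $\PP_X$-probability at least $1-\e$,
$$
\int_\R(1+|t|^{-1/4})\,|\widehat f(t)|^2\,\dd t\le C_1Ua^2 .
$$
\end{prop}

The second provides a function of size $a$ that correlates with $f$ and is not concentrated on a small set.

\begin{prop}\label{prop:test}
For any $\e>0$ there are $c_2,C_2>0$ with the following property. For any $\eta\in(0,\frac12)$ there is
$C_3$ such that, with $\PP_X$-probability at least $1-\e$, some $g\in L^2(\R)$ satisfies
$$
\Big|\int_\R f\bar g\Big|\ge c_2\eta Ua^2,\qquad
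\int_{|u|>U}|g|^2\le C_2\eta^3Ua^2,\qquad
\int_{-U}^U|g|^4\le C_3Ua^4 .
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:f}]
Apply both propositions with $\e/2$, choosing $\eta$ so small that $(C_1C_2\eta)^{1/2}\le c_2/2$.
Constants in this proof depend on $\e$, and norms are taken on $[-U,U]$. By Plancherel's theorem and
the Cauchy--Schwarz inequality, the range $|u|>U$ contributes at most $\frac12c_2\eta Ua^2$ to
$\int f\bar g$. By H\"older's inequality,
$$
\tfrac12c_2\eta Ua^2\le\|f\|_1^{1/2}\|f\|_2^{1/2}\|g\|_4\ll\|f\|_1^{1/2}\,U^{1/2}a^{3/2}.
$$
So $\|f_1\|_1\ge c_3Ua$ for some $c_3>0$, while $\|f_1\|_2\ll U^{1/2}a$.

Fix $H\ge1$. For $u\in[-U,U-H]$ let $I(u)$ and $I^*(u)$ be the averages of $f_1$ and of $|f_1|$ over
$[u,u+H]$. Averaging multiplies the Fourier transform by a function of modulus at most
$\min(1,2/(H|t|))\le(2/(H|t|))^{1/8}$. Proposition \ref{prop:energy} therefore gives
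$\|I\|_2\ll H^{-1/8}U^{1/2}a$.

Suppose that $f_1$ has $R$ sign changes. Then $I^*=|I|$ outside a set of measure at most $HR$. Also
$\|I^*\|_2\le\|f_1\|_2$ and $\int I^*\ge\|f_1\|_1-\sqrt{2H}\|f_1\|_2$. It follows that
$$
c_3Ua\le\sqrt{2U}\,\|I\|_2+(\sqrt{HR}+\sqrt{2H})\|f_1\|_2
\ll H^{-1/8}Ua+\sqrt{H(R+1)U}\,a .
$$
Taking for $H$ a large enough constant, we obtain $R\gg U$.
\end{proof}

\section{Upper Bound on the Energy}\label{sec:energy}

This section proves Proposition \ref{prop:energy}. By symmetry we only consider $t>0$. Let $K$ be a
large integer. Put $\Delta_b=[e^{-b},e^{1-b}]$ for $1\le b<k$ and $\Delta_k=[0,e^{1-k}]$. Put
$\Delta^b=[e^{b-1},e^b]$ for $1\le b\le n/8$. Write $b_1=2b+K$ and $k_0=\lfloor n/2\rfloor$.
Let $\mathcal G$ be the event that the following two conditions hold.
\begin{enumerate}
\item[(a)] For all $1\le b\le k$ and $t\in\Delta_b$, we have $\sum_{j\le b}Y_j(t)\le K+\frac34b$.
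\item[(b)] For all $1\le b\le n/8$, $t\in\Delta_b\cup\Delta^b$ and $b_1<j\le k_0$, we have
$$
|Y_j(t)|\le j,\qquad\sum_{b_1<i\le j}(Y_i(t)-1)\le2b_1+10\log j .
$$
\end{enumerate}

\subsection{The barriers hold}
We claim that $\PP_X(\mathcal G^{\rm c})\le\e/2$ if $K$ is large. We split each $Y_j$ into its linear
and quadratic parts, and bound the linear parts by Lemma \ref{le:sup}.

In (a), the quadratic part is at most $b/2+\OO(1)$. Lemma \ref{le:sup} applies with
$\sigma^2=b+\OO(1)$ and $x=K/2+b/4$. The probability of failure is
$\ll\sum_bx^2e^{-x/8}+\oo(1)\ll e^{-K/20}+\oo(1)$.

In (b), $2t$ is separated at every scale $j>b_1$. The quadratic part of $Y_j$ is at most $1$ in
absolute value. Lemma \ref{le:sup} with $\sigma=1$ and $x=j-1$ shows that the first inequality fails
with probability
$$\ll\sum_b\sum_{j>b_1}e^{b+j}j^2e^{-(j-1)^2/2}+\oo(1)\ll e^{-K}+\oo(1).$$
For the second, note that $\PP_X(p\mid d)\ll1/p$ for $p\le y$. Hence the sum of $1/p$ over the primes
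$p\mid d$ with $\exp(e^K)<p\le y$ is at most $1$, except with probability $\OO(e^{-K})$. In that case
\eqref{eq:pnt} shows that the quadratic part of $\sum_{b_1<i\le j}Y_i$ is at most $2$. For the linear
part we take $2\sigma^2=j-b_1+2$ and $x=j+b_1+10\log j-2$. Then
$x^2/(2\sigma^2)\ge j+3b_1+20\log j-6$, so the probability of failure is
$$\ll\sum_b\sum_{j>b_1}e^{b-3b_1}j^{-18}+\oo(1)\ll e^{-K}+\oo(1).$$
This proves the claim.

\subsection{First moment under the barriers}
For $t\in\Delta_b$, let $w_1(t)$ be the probability that $\sum_{j\le b}Y_j(t)+\xi'\le K+\frac34b$,
where $\xi'$ is a standard Gaussian variable. Then $w_1(t)\ge\frac12$ on $\mathcal G$. By
\eqref{eq:AY} and Chernoff's bound for $\xi'$,
\begin{equation}\label{eq:w1}
|A_b(t)|^2w_1(t)\ll_Ke^{3b/2}.
\end{equation}
For $b\le n/8$, let $\mathcal A_b$ be the set of $(u_j)_{b_1<j\le k_0}$ such that, for all $j$,
$$|u_j|\le2j,\qquad\sum_{b_1<i\le j}(u_i-1)\le2b_1+10\log j+1.$$
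As $\sum_{j>K}|\xi_j|\le1$ with probability at least $\frac12$, we have
$w_{\mathcal A_b}(t)\ge\frac12$ on $\mathcal G$ for $t\in\Delta_b\cup\Delta^b$. By \eqref{eq:wW},
Lemma \ref{le:gauss} and \eqref{eq:curved},
\begin{equation}\label{eq:w2}
\E\big[|A_{b_1,k_0}(t)|^2w_{\mathcal A_b}(t)\big]\ll e^{k_0-b_1}\,b_1\,n^{-1/2}.
\end{equation}

Let $t\in\Delta_b$ with $b\le n/8$. Apply Lemma \ref{le:transfer} to $w_1w_{\mathcal A_b}A^\flat B$.
In the model, the five ranges of primes delimited by the scales $b,b_1,k_0,k$ are independent. Using
\eqref{eq:w1}, \eqref{eq:w2}, \eqref{eq:meanA} and Lemma \ref{le:rough}(i), we find
$$
\E_X\big[\1_{\mathcal G}|A^\flat B(t)|^2\big]
\ll_Ke^{3b/2}\cdot e^{b_1-b}\cdot e^{k_0-b_1}b_1n^{-1/2}\cdot e^{k-k_0}\cdot e^{n-k}
\ll_Kb\,e^{b/2}Ua^2 .
$$
For $t\in\Delta^b$ we omit $w_1$ and use $\E|A_b|^2\ll e^{3b}$. This gives the bound
$\OO_K(be^{2b}Ua^2)$. For $t\in\Delta_b$ with $b>n/8$ we omit $w_{\mathcal A_b}$, and obtain
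$\OO_K(e^{b/2+k+3(n-k)})$. For the remaining $t\gg e^{n/8}$ we use no weight, and the bound is
$e^{\OO(n)}$.

Now $\int_{\Delta_b}t^{-1/4}\dd t\ll e^{-3b/4}$ and $|\Gamma(\frac12+\ii t)|^2\ll e^{-\pi t}$. Summing
over all ranges,
$$
\E_X\Big[\1_{\mathcal G}\int_0^\infty(1+t^{-1/4})|\widehat f(t)|^2\dd t\Big]
\ll_KUa^2+e^{n-n/32+2n^{1/4}}\ll Ua^2 .
$$
Markov's inequality completes the proof of Proposition \ref{prop:energy}.

\section{The Test Function}\label{sec:test}

We now prove Proposition \ref{prop:test}. Let $r$ be a large fixed integer. For a vector
$(u_j)_{r<j\le k}$ write
$$v_j=\sum_{r<i\le j}(u_i-1),\qquad\beta_j=\frac r4-10\log j,$$
and define
$$
\mathcal A=\big\{\,|u_j|\le2j\text{ and }v_j\le\beta_j\text{ for all }r<j\le k,\quad v_k\le-n^{1/3}\big\}.
$$
Set $w=w_{\mathcal A}$, $W=W_{\mathcal A}$ and $\mu=e^{k-r}\varrho(\mathcal A)$. Lemma
\ref{le:ballot} gives $n^{-1/2}\ll\varrho(\mathcal A)\ll rn^{-1/2}$, so $\mu\asymp_re^ka^2$. The
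condition on $v_k$ gives the deterministic bound
\begin{equation}\label{eq:sup}
W(t)\le e^{2k-2n^{1/3}} .
\end{equation}

\subsection{Second moment}
We first show that
\begin{equation}\label{eq:var}
\E\Big(\int_1^2W(t)\,\dd t-\mu\Big)^2\ll\frac{\mu^2}r .
\end{equation}
Let $t,t'\in[1,2]$. Then $2t$, $2t'$ and $t+t'$ are separated at all scales $j>r$. Lemma
\ref{le:gauss} gives $\E W(t)=(1+\OO(1/r))\mu$. If $t-t'$ is also separated at all scales in $(r,k]$,
it gives $\E[W(t)W(t')]=(1+\OO(1/r))\mu^2$.

Otherwise, let $b$ be the last scale in $(r,k]$ with $|t-t'|<b^4e^{-b}$. Split the integral defining
$W(t')$ according to $v_b\in(\beta_b-l-1,\beta_b-l]$, for integers $l\ge0$. Since $\beta_j$ decreases,
$$
W(t')\le\sum_{l\ge0}e^{2(b-r)+2\beta_b-2l}\,W_{\mathcal A'_l}(t'),
$$
where $\mathcal A_l'$ consists of the $(u_j)_{b<j\le k}$ with $|u_j|\le2j$ and
$\sum_{b<i\le j}(u_i-1)\le l+1$ for all $j$. By \eqref{eq:flat},
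$$\varrho(\mathcal A'_l)\ll(l+1)(k-b+1)^{-1/2}\ll(l+1)\,b\,\varrho(\mathcal A).$$
Lemma \ref{le:gauss} then yields
$$
\E[W(t)W(t')]\ll\mu\cdot e^{2(b-r)+2\beta_b}\,e^{k-b}\,b\,\varrho(\mathcal A)=\mu^2e^{b-r/2}b^{-19}.
$$
The pairs $(t,t')$ with a given $b$ have measure $\OO(b^4e^{-b})$. Their total contribution is
$\OO(\mu^2e^{-r/2})$, and \eqref{eq:var} follows.

\subsection{Definition of $g$ and correlation with $f$}
Let $V=\eta U$ and
$$
P(t)=\sum_{e^V<p\le e^{2V}}\frac{\chi(p)}{p^{1/2+\ii t}},\qquad C(t)=B_{e^V}(t)P(t).
$$
The coefficients $c(m)$ of $C$ lie in $\{0,1\}$ and are supported on rough $m\le e^{3V}\le M$. By
\eqref{eq:sieve}, $s:=\sum c(m)/m\asymp Ve^{-k}$. We define $g$ by
$$
\widehat g=\Psi C,\qquad
\Psi(t)=\1_{[1,2]}(t)\,\frac{w(t)A^\flat(t)}{|A_r(t)|^2\,\Gamma(\frac12-\ii t)} .
$$
Here $|A_r|^{-2}$ is a polynomial in a fixed number of the $\chi(p)$, and $|A_r|\asymp_r1$. By
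\eqref{eq:f},
$$
J:=2\pi\int_\R f\bar g=\int_1^2w\,|A^\flat|^2|A_r|^{-2}B\overline C\,\dd t .
$$
Lemma \ref{le:transfer} applies to $J-s\mu$. In the model, $J$ may be replaced by
$\int\nu B\overline C$, where
$$\nu=w|A_{r,k}|^2=(1+\OO(1/r))W.$$
Condition on the primes up to $y$ and apply Lemma \ref{le:rough}(ii). By \eqref{eq:sup}, the error
term there has expectation
\begin{equation}\label{eq:err}
\ll e^{9(n-k)-k}\,\E\int_1^2W^2\ll e^{9n^{1/4}-2n^{1/3}}e^k\mu=\oo(\mu^2).
\end{equation}
With \eqref{eq:var} this gives $\E_X|J-s\mu|^2\ll s^2\mu^2/r$. Fix $r=r(\e)$ large enough. Then
$$|J|\ge s\mu/2\gg_rVa^2$$
with $\PP_X$-probability at least $1-\e/3$. This is the first assertion of the proposition.

In the rest of the section, $\Psi$ is understood with $A$ in place of $A^\flat$ whenever we work in
the model. Since $w\le1$, we then have $|\Psi|^2\ll_rW$ by \eqref{eq:wW}.

\subsection{Localization}
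For $|u|>U$, the average of $|e^{\ii\theta u}-1|^2$ over $\theta\in[0,2/U]$ is at least $1$. Hence
\begin{equation}\label{eq:loc}
\int_{|u|>U}|g|^2\ll U\int_0^{2/U}\int_\R|\widehat g(t+\theta)-\widehat g(t)|^2\,\dd t\,\dd\theta .
\end{equation}
By Lemma \ref{le:transfer} it suffices to estimate the integrand in the model, where $\Psi$, $B_{e^V}$
and $P$ are independent. Let $t\in(1,2)$. We have $\E|\Psi|^2\ll_re^ka^2$. Lemma \ref{le:rough}(i)
gives $\E|C|^2\ll Ve^{-k}$, and by partial summation also $\E|C'|^2\ll V^3e^{-k}$.

To bound $\Psi'$, note that $|w'|\ll n^2\sum_j|Y_j'|$. Under the probability measure with density
proportional to $|A(t)|^2$, the $\chi(p)$ are independent with mean $\OO(p^{-1/2})$. Each $Y_j'(t)$,
and also $A'(t)/A(t)$, is a linear form in the $\chi(p)$, $p\le y$, with coefficients
$\OO(p^{-1/2}\log p)$, up to an error $\OO(e^k)$. So each has second moment $\OO(e^{2k})$ under this
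measure. As $\E|A(t)|^2\ll e^k$, we get $\E|\Psi'|^2\ll_rn^6e^{3k}$. Altogether,
$$
\E|\widehat g(t)|^2\ll_rVa^2,\qquad
\E|\widehat g\,'(t)|^2\ll_rV^3a^2+n^6e^{2k}V\ll V^3a^2 .
$$
We use the second bound when $t$ and $t+\theta$ both lie in $[1,2]$. We use the first when only one of
them does, which happens for a set of $t$ of measure $\OO(1/U)$. The mean of \eqref{eq:loc} is
therefore $\ll_r\eta^3Ua^2$, with a constant independent of $\eta$. By Markov's inequality, the second
assertion holds with probability at least $1-\e/3$.

\subsection{Fourth moment}
Apply Lemma \ref{le:transfer} to $g(u)^2$. Let $\widehat G=\Psi B_{e^V}$, so that
$$g(u)=\sum_{e^V<p\le e^{2V}}\frac{\chi(p)}{\sqrt p}\,G(u-\log p).$$
In the model, condition on the primes up to $e^V$, which determine $G$. Chebyshev's bound for primes
and \eqref{eq:PP} show that the conditional mean of $|g(u)|^4$ is
$$
\ll\Big(\sum_{e^V<p\le e^{2V}}\frac{|G(u-\log p)|^2}p\Big)^2
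\ll\Big(\frac1V\int_1^2|\Psi|^2|B_{e^V}|^2\dd t\Big)^2
\ll_r\Big(\frac1V\int_1^2W|B_{e^V}|^2\dd t\Big)^2 .
$$
By Lemma \ref{le:rough}(ii), \eqref{eq:var} and \eqref{eq:err}, the last expression has mean
$\ll V^{-2}(Ve^{-k})^2\mu^2\ll_ra^4$. Integrating over $|u|\le U$ and applying Markov's inequality
gives the third assertion with probability at least $1-\e/3$. This proves Proposition \ref{prop:test}.

\section{Decoupling the Small Primes}\label{sec:small}

\subsection{Nonnegative polynomials}

\begin{lemma}\label{le:dom}
If $Q=\sum_{m\le X^{1/10}}q(m)\chi(m)$ is nonnegative on $\{0,\pm1\}^{\rm primes}$, then
$$\E_XQ\ll\E Q+X^{-1/4}\sum_m|q(m)|.$$
\end{lemma}

\begin{proof}
For the family of all discriminants this follows from the standard estimate
$\E_X\chi(m)=\E\chi(m)+\OO(mX^{-1/2})$, see for example \cite[Section 4]{GS}.

For the family of primes, $\chi_d(m)$ is the Legendre symbol of $m$ modulo $|d|$. Replace each $m$ in
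$Q$ by its squarefree part. The resulting polynomial $Q_1$ agrees with $Q$ on
$\{\pm1\}^{\rm primes}$, and its constant term is $\E Q$. It is affine in each $\chi(p)$, so it is
nonnegative on $\{0,\pm1\}^{\rm primes}$.

Let $\lambda_h$, $h\le X^{1/10}$, be Selberg's sieve weights \cite[Section 3.2]{MV}. They satisfy
$\lambda_1=1$, $|\lambda_h|\le1$ and $\sum_{X<l\le2X}(\sum_{h\mid l}\lambda_h)^2\ll X/\log X$. The sum
of $Q$ over the family is at most
$$
\sum_{\substack{X<l\le2X\\ l\text{ odd}}}\Big(\sum_{h\mid l}\lambda_h\Big)^2
Q_1\Big(\Big(\frac{\cdot}{l}\Big)\Big).
$$
The constant term of $Q_1$ contributes $\OO(X\,\E Q/\log X)$. For squarefree $m>1$, the Jacobi symbol
$(\frac ml)$, restricted to odd $l$, is a nonprincipal character modulo $4m$. Its sum against the sieve
weights is $\OO(X^{1/5}m)$. Dividing by $\#\mathcal F(X)\gg X/\log X$ proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{le:transfer}}
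Let $\Phi$ be a weight, seen as a function of $(Z_1,\dots,Z_N)$. It is the convolution of a function
bounded by $1$ with a product of Gaussian densities. Multiply the Fourier transform of each density by
a smooth cutoff, equal to $1$ on $[-n^4,n^4]$ and supported in $[-2n^4,2n^4]$. This changes the density
by $\OO(e^{-n^4/3})$ in $L^1$. We obtain a real function $\widetilde\Phi$ with
$|\Phi-\widetilde\Phi|\le e^{-n^3}$. By Bernstein's inequality, its partial derivatives of order $l$
are bounded by $2(2n^4)^l$.

Let $D=2n^{14}$, and let $T$ be the Taylor polynomial of $\widetilde\Phi$ at $0$ of degree $D-1$. Then
$$
|\Phi-T|\le E:=e^{-n^3}+\frac{2(4n^5)^D}{D!}\sum_{i\le N}Z_i^D .
$$
As polynomials in $\chi$, both $T$ and $E$ have length and sum of absolute coefficients at most
$\exp(\OO(n^{14}e^k))=X^{\oo(1)}$. Khintchine's inequality gives
$(\E|Z_i|^q)^{1/q}\ll n\sqrt q$ for $q\ge1$. Hence $(\E E^4)^{1/4}\ll e^{-n^3}$.

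Put $\widetilde Z=\int T_\theta Q_\theta\,\dd\lambda$. By the Cauchy--Schwarz inequality,
$$
|Z-\widetilde Z|^2\le E^*:=e^{\OO(n)}\int E_\theta^2|Q_\theta|^2\,\dd|\lambda|,
\qquad\text{and}\qquad\E E^*\ll e^{-n^3}.
$$
Both $|\widetilde Z|^2$ and $E^*$ are nonnegative polynomials, with length and sum of absolute
coefficients at most $X^{1/50+\oo(1)}$. Lemma \ref{le:dom} gives
$$
\E_X|Z|^2\le2\E_X|\widetilde Z|^2+2\E_XE^*\ll\E|\widetilde Z|^2+e^{-n^3}\ll\E|Z|^2+e^{-n^3}.
$$

\subsection{Proof of Lemma \ref{le:gauss}}
Suppose that $2t$, $2t'$ and $t\pm t'$ are separated at scale $j$. By \eqref{eq:pnt}, the vector
$(Y_j(t),Y_j(t'))$ has mean $\OO(j^{-4})$ and covariance matrix $\frac12{\rm Id}+\OO(j^{-4})$. It is a
sum of independent vectors of size $\OO(p^{-1/2})$.

The function $(x,x')\mapsto\varphi_j(u-x)\varphi_j(u'-x')$ has third derivatives $\OO(j^{10})$. By
Lindeberg's replacement argument, its mean at $(Y_j(t),Y_j(t'))$ differs from its mean at a Gaussian
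vector with the same first two moments by
$$\ll j^{10}\sum_{\log p>e^{j-1}}p^{-3/2}\ll j^{10}\exp(-e^{j-1}/2).$$
The Gaussian mean is the value at $(u,u')$ of a Gaussian density, again with mean $\OO(j^{-4})$ and
covariance $\frac12{\rm Id}+\OO(j^{-4})$. Let $\gamma(u)=\pi^{-1/2}e^{-u^2}$. For $|u|,|u'|\le2j$ we
have $\gamma(u)\gamma(u')\gg e^{-8j^2}$, so
$$
\E\big[\varphi_j(u-Y_j(t))\varphi_j(u'-Y_j(t'))\big]=(1+\OO(j^{-2}))\,\gamma(u)\gamma(u').
$$
In the same way, $\E\varphi_j(u-Y_j(t))=(1+\OO(j^{-2}))\gamma(u)$ when $2t$ is separated. Different
scales are independent, and $e^{2u}\gamma(u)=e\,\gamma(u-1)$. Multiplying over $j$ and integrating
proves both assertions.

\section{Decoupling the Large Primes}\label{sec:large}

We prove Lemma \ref{le:rough}. All integer variables in this section are rough and at most $M$. By
\eqref{eq:sieve}, the sum of the reciprocals of such integers is $\OO(e^{n-k})$. We use that
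$\E\chi(m)=0$ unless $m$ is a square, and that $\PP(\chi(m)=0)\le y^{-1}\log m$ for rough $m$.

\subsection{Pointwise bounds}
If $mm'$ is a square, then $m=qh^2$ and $m'=qh'^2$ with $q$ squarefree. Therefore
$$
\E|B_x(t)|^2=\sum_{q\le x}\frac{\mu^2(q)}q\Big|\sum_{h\le\sqrt{x/q}}h^{-1-2\ii t}\Big|^2+\oo(1),
$$
where $\mu$ is here the M\"obius function. Bounding the inner sum trivially gives the first part of (i).

Now let $e^{-n/8}\le|t|\le e^{n/8}$. For $h>1$ write $h=h_1p$, where $p$ is the largest prime factor.
Given $h_1$, the prime $p$ runs over an interval above $y$, so \eqref{eq:pnt} applies. The inner sum is
thus $1+\OO(e^{n-k}e^{n/8-k})=\OO(1)$. The second part of (i) follows from \eqref{eq:sieve}.

\subsection{Concentration}
Extend $\nu$ by zero. Then
$$
\int\nu D\overline{D'}\,\dd t
=\sum_{m_1,m_2}\frac{c(m_1)c'(m_2)\chi(m_1m_2)}{\sqrt{m_1m_2}}\,\widehat\nu\Big(\log\frac{m_1}{m_2}\Big).
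$$
The terms $m_1=m_2$ give the main term in (ii). Their error has mean square
$\ll e^{2(n-k)}y^{-1}\log M\int\nu^2$, which is acceptable. By the inequality
$2|xx'|\le|x|^2+|x'|^2$, the sum of the other terms has mean square at most
\begin{equation}\label{eq:four}
\sum_{\substack{m_1m_2m_3m_4=\square\\ m_1\ne m_2}}
\frac{|\widehat\nu(\log(m_1/m_2))|^2}{\sqrt{m_1m_2m_3m_4}} .
\end{equation}
Pairing off the occurrences of each prime, we can write $m_i=h_i^2\prod_{j\ne i}h_{ij}$ with
$h_{ij}=h_{ji}$. The denominator in \eqref{eq:four} is then the product of these ten variables, and
$$
\frac{m_1}{m_2}=\frac{h_1^2h_{13}h_{14}}{h_2^2h_{23}h_{24}} .
$$
Since $m_1\neq m_2$, one of the six variables on the right exceeds $1$. We sum over it first. By
\eqref{eq:sieve} and \eqref{eq:PP}, uniformly in $x\in\R$ and $l\in\{\pm1,\pm2\}$,
$$
\sum_{h>1}\frac{|\widehat\nu(x+l\log h)|^2}h\ll e^{-k}\int\nu^2 .
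$$
Each of the other nine variables contributes $\OO(e^{n-k})$. This proves (ii).

\appendix

\section{Estimates on Sums over Primes}

By the prime number theorem and partial summation, there is $c>0$ such that for $2\le x<x'$ and
$\theta\ne0$,
\begin{equation}\label{eq:pnt}
\begin{aligned}
\sum_{x<p\le x'}\frac1p&=\log\frac{\log x'}{\log x}+\OO(e^{-c\sqrt{\log x}}),\\
\sum_{x<p\le x'}\frac1{p^{1+\ii\theta}}&\ll\frac1{|\theta|\log x}+(1+|\theta|)e^{-c\sqrt{\log x}} .
\end{aligned}
\end{equation}
Expanding each Euler factor, we find
$$\E|A_{i,j}(t)|^2\asymp\exp\Big(\sum_{e^i<\log p\le e^j}\frac{1+2\cos(2t\log p)}p\Big).$$
Consequently,
\begin{equation}\label{eq:meanA}
\E|A_{i,j}(t)|^2\ll e^{3(j-i)}\ \text{ for all }t,\qquad
\E|A_{i,j}(t)|^2\ll e^{j-i}\ \text{ if }e^{-i}\le|t|\le e^i .
\end{equation}
We also use the standard sieve estimates \cite[Chapters 3 and 7]{MV}
\begin{equation}\label{eq:sieve}
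\sum_{\substack{x<m\le ex\\ m\text{ rough}}}\frac1m\ll e^{-k}\quad(x\ge1),\qquad
\sum_{\substack{m\le x\\ m\text{ rough}}}\frac1m\asymp e^{-k}\log x\quad(x\ge y).
\end{equation}

Let $q\geq1$ be a fixed integer. If $|c(m)|\le1$ and the prime factors of every $m$ in the support of
$c$ are at most $M$, then
\begin{equation}\label{eq:crude}
\E\Big|\sum_m\frac{c(m)\chi(m)}{\sqrt m}\Big|^{2q}
\le\sum_{\substack{m_1\cdots m_{2q}=\square\\ p\mid m_i\Rightarrow p\le M}}\frac1{\sqrt{m_1\cdots m_{2q}}}
=\prod_{p\le M}\Big(1+\OO_q\Big(\frac1p\Big)\Big)=e^{\OO_q(n)} .
\end{equation}
For $A-A^\flat$ all the $m_i$ are smooth and exceed $M$. Inserting the factors $(m_i/M)^{1/\log y}$ in
the same computation gives
\begin{equation}\label{eq:rankin}
\E|A(t)-A^\flat(t)|^{2q}\le\exp\big(-2qe^{-k}\log M+\OO_q(n)\big)\le e^{-2qn^3}.
\end{equation}

\section{Ballot Estimates}

Let $G_i$ be a random walk started at $0$, with centered Gaussian steps of variance $\frac12$. We use
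the classical ballot estimates, see \cite{Koz} and \cite[Section 2]{AS}. For $x,l,N\ge0$,
\begin{gather}
\PP\Big(\max_{i\le N}G_i\le x\Big)\ll\frac{1+x}{\sqrt{N+1}},\qquad
\PP\Big(\max_{i\le N}G_i\le1\Big)\gg\frac1{\sqrt{N+1}},\label{eq:flat}\\
\PP\Big(\max_{i\le N}G_i\le x,\ G_N\ge x-l\Big)\ll\frac{(1+x)(1+l)^2}{(N+1)^{3/2}} .\label{eq:end}
\end{gather}
They imply the following known bound for a curved barrier:
\begin{equation}\label{eq:curved}
\PP\big(G_i\le x+10\log(1+i)\text{ for all }i\le N\big)\ll\frac{1+x}{\sqrt{N+1}} .
\end{equation}
Indeed, if the maximum of the walk is at most $2x$, we apply \eqref{eq:flat}. Otherwise the maximum is
attained at some $i$ with $x<10\log(1+i)$, and it is at most $20\log(1+i)$. Apply \eqref{eq:end} to the
first $i$ steps in reverse order, and \eqref{eq:flat} to the remaining steps. The probability for a
given $i$ is $\ll\log^2(2+i)\,(1+i)^{-3/2}(N-i+1)^{-1/2}$. These bounds sum to $\OO((N+1)^{-1/2})$.

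\begin{lemma}\label{le:ballot}
If $r$ is a large enough constant, the set $\mathcal A$ of Section \ref{sec:test} satisfies
$n^{-1/2}\ll\varrho(\mathcal A)\ll rn^{-1/2}$.
\end{lemma}

\begin{proof}
Under $\varrho$, the sequence $v_j$ is the walk $G_{j-r}$. The upper bound follows from
\eqref{eq:flat}. For the lower bound, let $\mathcal B$ be the event that $v_j\le1$ for all $j$. It has
probability $\gg n^{-1/2}$. We bound the parts of $\mathcal B$ on which a condition of $\mathcal A$ fails.

If $v_j>\beta_j$ on $\mathcal B$, then $j\ge e^{r/50}\ge2r$ and $v_j\ge-10\log j$. By \eqref{eq:end},
\eqref{eq:flat} and the Markov property, this happens for some $j$ with probability
$$
\ll\sum_{e^{r/50}\le j\le k}\frac{(\log j)^3}{j^{3/2}\sqrt{k-j+1}}\ll e^{-r/200}n^{-1/2}.
$$
Next, given that the step $u_j-1$ equals $x$, on $\mathcal B$ the walk formed by the other steps stays
below $1+|x|$. By \eqref{eq:flat}, the event that $|u_j|>2j$ for some $j$ contributes
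$\ll n^{-1/2}\sum_{j>r}e^{-j}$. Finally, by \eqref{eq:end}, the event $v_k>-n^{1/3}$ contributes
$\ll n^{-5/6}$. For large $r$, these three parts make up less than half of $\mathcal B$.
\end{proof}

\section{Discretization}

If $\widehat G$ is supported in $[-2,2]$, then Sobolev's inequality and Plancherel's theorem give
\begin{equation}\label{eq:PP}
\sum_{l\in\mathbb Z}\max_{[l,l+1]}|G|^2\ll\int_\R(|G|^2+|G'|^2)\ll\int_\R|\widehat G|^2 .
\end{equation}

\begin{lemma}\label{le:sup}
Let $j\le k$, and let $S(t)=\sum\chi(p)p^{-1/2}\cos(t\log p)$, where the sum is over a set of primes
with $\log p\le e^j$. Let $\Delta$ be an interval of length at most $e^n$ on which
$\sum p^{-1}\cos^2(t\log p)\le\sigma^2$, where $\sigma\ge1$. Then for $\sigma\le x\le n^2$,
$$
\PP_X\Big(\max_\Delta|S|>x\Big)\ll(1+|\Delta|e^j)\,x^2e^{-x^2/(2\sigma^2)}+X^{-1/5}.
$$
\end{lemma}

\begin{proof}
Let $q=\lceil x^2/(2\sigma^2)\rceil$. Choose $\lambda\asymp e^j$ with
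$\sum p^{-1}\log^2p\le\lambda^2$. Since $|S|^{2q-1}|S'|\le\lambda(S^{2q}+(S'/\lambda)^{2q})$, we have
$$
\max_\Delta S^{2q}\le\Big(\frac1{|\Delta|}+2q\lambda\Big)\int_\Delta\big(S^{2q}+(S'/\lambda)^{2q}\big)\dd t .
$$
The right-hand side is a nonnegative polynomial in $\chi$, with length and sum of absolute
coefficients $X^{\oo(1)}$. The even moments of $\chi(p)$ are at most those of a standard Gaussian
variable. Hence $\E S^{2q}$ and $\E(S'/\lambda)^{2q}$ are both
$$\ll(2q\sigma^2/e)^q\ll x^{2q}e^{-x^2/(2\sigma^2)}.$$
Lemma \ref{le:dom} and Markov's inequality finish the proof.
\end{proof}

\end{document}
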